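\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\J}{\mathbb J}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathfrak B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\pt}{\mathsf p}
\newcommand{\ot}{\otimes}
\newcommand{\ydh}{{}^H_H\mathcal{YD}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lv}{\operatorname{lv}}
\newcommand{\hgt}{\operatorname{ht}}
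\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gdim}{\operatorname{GKdim}}

\begin{document}

\title[Finite GK-dimension and finite root systems]{On finite GK-dimensional Nichols algebras of semisimple type: arbitrary rank and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nichols algebra of a finite-dimensional semisimple Yetter--Drinfeld module has finite root system whenever its Gelfand--Kirillov dimension is finite. The field and the Hopf algebra, with bijective antipode, are arbitrary. This extends the theorem of Angiono and Garc\'ia Iglesias on diagonal type in characteristic zero, and settles a conjecture of Andruskiewitsch on racks of type C.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the relation between the growth of a Nichols algebra and the size of its root system. Its starting point is a conjecture of Andruskiewitsch, Angiono and Heckenberger \cite{AAH1}, formulated over an algebraically closed field of characteristic zero.

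\begin{conjecture}\label{conj}
A Nichols algebra of diagonal type with finite Gelfand--Kirillov dimension has finite root system.
\end{conjecture}

This was proved for rank two in \cite{AAH2}, for rank three and for Cartan type in \cite{AG1}, and for every rank in \cite{AG2}. These works assume characteristic zero and use the classification in \cite{H}. The last two also rely on computer calculations.

Root systems are defined much more generally, for tuples of simple Yetter--Drinfeld modules \cite{AHS,HS1}. We prove the statement in that generality. The terminology is recalled in \S\ref{sec:pre}.

\begin{theorem}\label{thm:main}
Let $H$ be a Hopf algebra with bijective antipode over any field, and let $M=(M_1,\dots,M_\theta)$ be a tuple of finite-dimensional simple objects of $\ydh$. The following are equivalent.
\begin{enumerate}
\item $\gdim\B(M)<\infty$.
\item $M$ admits all reflections, it has finitely many real roots, and $\gdim\B(M_\beta)<\infty$ for every positive real root $\beta$.
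\end{enumerate}
\end{theorem}

The proof uses neither a classification nor a computer. Combining the theorem with known results on finite root systems, we obtain that
\begin{itemize}
\item Conjecture \ref{conj} holds in every characteristic, in Corollary \ref{cor:diag};
\item the lists of Heckenberger and Vendramin \cite{HV1,HV2} over non-abelian groups remain complete when finite dimension is weakened to finite $\gdim$, in Corollary \ref{cor:groups};
\item racks of type C give Nichols algebras of infinite $\gdim$, as conjectured in \cite[\S1.5]{A}, in Corollary \ref{cor:typeC}.
\end{itemize}
The theorem reduces finiteness of $\gdim$ to the case of a simple module, about which it says nothing. Nor does it give an explicit growth rate when the root system is infinite. For the related Noetherian condition in diagonal type, see \cite{AHV}.

\medbreak
The difficulty lies in rank two. There the real roots may grow exponentially, and they are then too sparse to force infinite $\gdim$. We show that in such a sparse root system some real root would have trivial double braiding with all the others, which is absurd. Working over an arbitrary Hopf algebra then makes the passage to higher rank short.

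Several ingredients have antecedents. Coideal subalgebras defined by half-spaces of degrees come from \cite{AAH2,AG1}, and Lemma \ref{lem:fact} is a factorization of Harder--Narasimhan type. Estimating growth by counting roots goes back to \cite{R,AAH1}. Proposition \ref{pro:det} is an analogue of the Shapovalov determinant formulas of Kac and Kazhdan \cite{KK} and, for diagonal type with finite root system, of Heckenberger and Yamane \cite{HY}. The principle behind \S\ref{step:limit}, that invariant measures on Noetherian spaces live on periodic points, appears in \cite{G,X}.

\medbreak
The paper is organized as follows. In \S\ref{sec:pre} we collect the facts we need from reflection theory. In \S\ref{sec:roots} we factorize a Nichols algebra along the rays of its grading, and express finite $\gdim$ in terms of the factors. In \S\ref{sec:crit} we compute Shapovalov determinants and derive a numerical criterion for a double braiding to be trivial. We apply it in \S\ref{sec:rank2} to settle rank two. In \S\ref{sec:all} we prove Theorem \ref{thm:main} and its corollaries.

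\section{Preliminaries}\label{sec:pre}

We fix a field $\kk$ and a Hopf algebra $H$ with bijective antipode. Let $\cC$ be the category of finite-dimensional objects of $\ydh$. It is rigid and braided, so its Grothendieck ring $K_0(\cC)$ is commutative and $X^{**}\simeq X$. We write $X\perp Y$ when $c^2=c_{Y,X}c_{X,Y}$ is the identity. This relation is symmetric. For fixed $Y$, it is preserved by direct sums, tensor products, duals and subquotients in $X$.

Let $\I=\{1,\dots,\theta\}$ and let $(\alpha_i)_{i\in\I}$ be the canonical basis of $\Z^\theta$. We denote by $|\cdot|$ the $\ell^1$-norm and by $\hgt$ the sum of the coordinates.

\subsection{Nichols algebras}\label{subsec:nichols}
Our general reference is \cite{HS2}. Let $M=(M_i)_{i\in\I}$ be a tuple of nonzero objects of $\cC$. The Nichols algebra $\B=\B(M)$ of $\bigoplus_iM_i$ is $\N_0^\theta$-graded, with $\deg M_i=\alpha_i$. We set
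\[
[\B]=\sum_\beta[\B^\beta]\,\mathbf x^\beta\in K_0(\cC)[[\mathbf x_1,\dots,\mathbf x_\theta]],
\]
and similarly for graded subobjects. Taking dimensions gives the Hilbert series. We have $\gdim\B<\infty$ exactly when $\dim\B^{\le n}$ is bounded by a polynomial in $n$.

For $\J\subset\I$, let $A=\B(M_\J)$ be the Nichols algebra of the corresponding subtuple, and let $K=K_\J(M)$ be the algebra of right coinvariants of the projection $\B\to A$. We use the following facts \cite[\S13.2]{HS2}.
\begin{itemize}
\item The multiplication $K\ot A\to\B$ is bijective.
\item The spaces $Z_i=(\ad A)(M_i)$, $i\notin\J$, are Yetter--Drinfeld modules over $A\#H$, and $K$ is the Nichols algebra of their direct sum.
\item If $M_i$ is simple, then so is $Z_i$.
\end{itemize}

\subsection{Weyl groupoid}\label{subsec:weyl}
Assume that all $M_j$ are simple. We can \emph{reflect} $M$ at $i$ if the numbers
\[
c_{ij}^M=-\sup\{r:(\ad M_i)^r(M_j)\ne0\},\qquad j\ne i,
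\]
are finite. In that case put $c_{ii}^M=2$ and $s_i(\alpha_j)=\alpha_j-c_{ij}^M\alpha_i$. Let $\rho_iM$ be the tuple with entries $M_i^*$ at $i$ and $(\ad M_i)^{-c_{ij}^M}(M_j)$ at $j\neq i$. By \cite[Theorem 3.12]{AHS}, see also \cite[Chapter 13]{HS2}, these entries are simple, $c_{ij}^{\rho_iM}=c_{ij}^M$, $\rho_i\rho_iM\simeq M$, and
\begin{equation}\label{eq:Krefl}
[K_{\{i\}}(\rho_iM)^\beta]=[K_{\{i\}}(M)^{s_i\beta}],\qquad\beta\in\Z^\theta.
\end{equation}
We say that $M$ \emph{admits all reflections} if every $M'=\rho_{i_k}\cdots\rho_{i_1}M$ is defined. To such an $M'$ corresponds $w=s_{i_1}\cdots s_{i_k}$, each factor being computed at the appropriate tuple. The vectors $\beta=w\alpha_j$ are the \emph{real roots} of $M$, and $M_\beta$ denotes $M'_j$. The Weyl groupoid is finite when there are finitely many real roots.

\section{Coideal subalgebras and root systems}\label{sec:roots}

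\subsection{Factorization along rays}
Here the $M_i$ need not be simple. Fix an injective additive map $\ell:\Z^\theta\to\mathbb R$. The letter $\mu$ stands for a primitive vector of $\N_0^\theta$, unless stated otherwise. Put
\[
\omega(\beta)=\omega_\mu(\beta)=\ell\big(\hgt(\mu)\beta-\hgt(\beta)\mu\big),
\]
so that $\ker\omega=\Z\mu$. When $\theta=2$ we require $\ell(\alpha_1-\alpha_2)=1$; then $\omega(\beta)=\det(\beta,\mu)$. Let $\B_{>0}$ be the sum of the $\B^\beta$ with $\omega(\beta)>0$, and define $\B_{<0}$, $\B_{\le0}$ likewise. We set
\begin{align*}
P_\mu&=\{b:\Delta(b)\in b\ot1+\B\ot\B_{>0}\},&E_\mu&=\{b:\Delta(b)\in\B_{\le0}\ot\B\},\\
N_\mu&=\{b:\Delta(b)\in1\ot b+\B_{<0}\ot\B\},&Q_\mu&=\textstyle\bigoplus_{r\ge0}E_\mu^{r\mu}.
\end{align*}
These are graded subalgebras of $\B$ in $\ydh$.

\begin{lemma}\label{lem:fact}
Multiplication gives isomorphisms
\[
P_\mu\ot E_\mu\simeq\B\simeq E_\mu\ot P_\mu,\qquad Q_\mu\ot N_\mu\simeq E_\mu\simeq N_\mu\ot Q_\mu.
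\]
Moreover, $[\B]=\prod_\mu[Q_\mu]$.
\end{lemma}

\begin{proof}
For a total order $\preceq$ on the group $\Z^\theta$, let
\[
L=\{b:\Delta(b)\in\B\ot\B_{\succeq0}\},\qquad R=\{b:\Delta(b)\in\B_{\preceq0}\ot\B\}.
\]
Let $R'\supseteq R$ be a graded right coideal subalgebra in $\ydh$. We claim that multiplication maps both $(R'\cap L)\ot R$ and $R\ot(R'\cap L)$ bijectively onto $R'$.

Let $\Delta_\beta$ be the component of $\Delta$ whose first tensorand has degree $\beta$. If $y\in L^\beta$ and $z\in R$, then $\Delta_{\beta'}$ kills $yz$ and $zy$ for $\beta'\succ\beta$, while
\[
\Delta_\beta(yz)=y\ot z,\qquad\Delta_\beta(zy)=c(z\ot y).
\]
This gives injectivity. Now let $0\neq b\in R'$ be homogeneous, and let $\beta$ be largest with $\Delta_\beta(b)\ne0$. By coassociativity and maximality, $\Delta_\beta(b)\in(R'\cap L)\ot R$. Subtracting from $b$ the product of $\Delta_\beta(b)$, or of $c^{-1}\Delta_\beta(b)$, lowers $\beta$. The claim follows by induction.

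Two orders refine $\omega$. For the one with $\mu\prec0$ we have $L=P_\mu$ and $R=E_\mu$, and we take $R'=\B$. For the other we have $R=N_\mu$ and $E_\mu\cap L=Q_\mu$, and we take $R'=E_\mu$.

Finally, order the finitely many $\mu$ with $|\mu|\le n$ by $\ell(\mu)/\hgt(\mu)$. In total degrees at most $n$, the first $N_\mu$ is $\kk$, the last $E_\mu$ is $\B$, and every other $N_\mu$ equals the preceding $E_{\mu'}$. This gives the product formula.
\end{proof}

We write $Q^\delta=Q^\delta(M)=Q_\mu^\delta$ for $\delta\in\N_0\mu$. We extend this by $Q^{-\delta}=(Q^\delta)^*$, and by $Q^\delta=0$ if $\delta$ has coordinates of both signs. Put
\[
d(\delta)=\dim Q^\delta,\qquad\sR(M)=\{\mu:Q_\mu\ne\kk\}.
\]

A series with constant term $1$ factors in exactly one way as a product, over $\mu$, of series in $\mathbf x^\mu$ with constant term $1$. If it is supported on a submonoid, so are the factors. Both statements follow by induction on the degree. In particular, $d$ and the Hilbert series determine each other up to any given total degree. Since $Q_{\alpha_i}=\B(M_i)$, we also have $[K_{\{i\}}]=\prod_{\mu\ne\alpha_i}[Q_\mu]$. Hence
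\begin{equation}\label{eq:string}
d(r\alpha_i+\alpha_j)=\dim(\ad M_i)^r(M_j),\qquad i\ne j,\ r\ge0.
\end{equation}
If the $M_j$ are simple and we can reflect at $i$, then \eqref{eq:Krefl} and the isomorphisms $\B^r(M_i^*)\simeq\B^r(M_i)^*$ give
\begin{equation}\label{eq:refl}
[Q^\delta(\rho_iM)]=[Q^{s_i\delta}(M)],\qquad\delta\in\Z^\theta.
\end{equation}
Thus real roots lie in $\pm\sR(M)$. For a real root $\beta$, the object $Q^\beta\simeq M_\beta$ is simple and $d(r\beta)=\dim\B^r(M_\beta)$ for $r\geq0$.

\subsection{Growth and real roots}

\begin{lemma}\label{lem:growth}
We have $\gdim\B<\infty$ if and only if there is $C$ such that
\begin{equation}\label{eq:growth}
\sum_\mu\log\dim Q_\mu^{\le n}\le C\log n\qquad\text{for all }n\ge2.
\end{equation}
In this case the modules $Z_i$ of \S\ref{subsec:nichols} are finite-dimensional. If moreover the $M_i$ are simple, then $M$ admits all reflections, and the Nichols algebras of all reflected tuples have finite $\gdim$.
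\end{lemma}

\begin{proof}
At most $(n+1)^\theta$ terms of the sum are nonzero, so Lemma \ref{lem:fact} gives
\[
\dim\B^{\le n}\le\prod_\mu\dim Q_\mu^{\le n}\le\dim\B^{\le n(n+1)^\theta}.
\]
This proves the equivalence. If $Z_i$ were infinite-dimensional, then by \eqref{eq:string} the sum in \eqref{eq:growth} for the pair $(\bigoplus_{j\in\J}M_j,M_i)$ would be at least $n\log2$. So we can reflect a tuple of simple objects at every vertex. By \eqref{eq:refl}, condition \eqref{eq:growth} passes to $\rho_iM$, with another constant.
\end{proof}

\begin{lemma}\label{lem:tits}
Let $M$ be a tuple of simple objects admitting all reflections. Let $\varphi:\Z^\theta\to\mathbb R$ be additive and negative on only finitely many positive real roots. Then there are $M'$ and $w$ as in \S\ref{subsec:weyl} with $\varphi(w\alpha_i)\ge0$ for all $i$. Every $\mu\in\sR(M)$ with $\varphi(\mu)<0$ is a real root.
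\end{lemma}

\begin{proof}
If $\varphi(\alpha_i)\geq0$ for all $i$, there is nothing to prove. Otherwise pick $i$ with $\varphi(\alpha_i)<0$. By \eqref{eq:refl}, $s_i$ maps $\sR(\rho_iM)\setminus\{\alpha_i\}$ bijectively onto $\sR(M)\setminus\{\alpha_i\}$, preserving real roots. So $\varphi s_i$ is negative on one positive real root fewer for $\rho_iM$, and we conclude by induction.
\end{proof}

\section{A criterion}\label{sec:crit}

In this section $M=(V,W)$ is any pair of nonzero objects of $\cC$. The \emph{level} $\lv(\beta)=\det(\alpha_1,\beta)$ is the coefficient of $\alpha_2$ in $\beta$. We put $A=\B(V)$ and $K=K_{\{1\}}(M)$. Until \S\ref{subsec:crit} we assume that $\kk$ is algebraically closed.

\subsection{Verma modules}
Let $\cH=\B\#H$. We write $b_{(1)}\ot b_{(2)}$ and $\cS_\cH$ for its coproduct and antipode, and $b^{(1)}\ot b^{(2)}$ and $\cS$ for those of $\B$. For $t\in\kk^2$, multiplication by $t^\beta$ in degree $\beta$ is a Hopf algebra endomorphism $\sigma_t$ of $\cH$.

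For $X\in\cC$, consider the $\cH$-module $\sM(X)=\cH\ot_HX=\B\ot X$, graded by the degree in $\B$. It has a graded $\cH$-coaction $\lambda_t(u)=u_{(-1)}\ot u_{(0)}$, which is the given coaction on $X$ and satisfies
\begin{equation}\label{eq:coaction}
\lambda_t(bu)=b_{(1)}u_{(-1)}\,\sigma_t\cS_\cH(b_{(3)})\ot b_{(2)}u_{(0)},\qquad b\in\cH.
\end{equation}
This is well defined by the Yetter--Drinfeld condition on $X$. We call $u$ \emph{$t$-singular} if $\lambda_t(u)\in H\ot\sM(X)$. In that case $\lambda_t(u)$ is given by the usual $H$-coaction of $\B\ot X$. If $Y\subset\sM(X)$ is a subobject in $\cC$ made of $t$-singular vectors, then the natural map $\sM(Y)\to\sM(X)$ is $\cH$-linear and $\lambda_t$-colinear, by \eqref{eq:coaction}.

Let $\pi$ be the projection onto the part of degree zero, respectively of level zero, both in $\cH$ and in $\sM(X)$. The formula
\[
u\longmapsto u_{(-2)}\,\cS_\cH\pi(u_{(-1)})\,\pi(u_{(0)})
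\]
defines a graded endomorphism $\Phi_t$, respectively $\Psi_t$, of $\sM(X)$, polynomial in $t$. Clearly $\Psi_t$ commutes with linear and colinear maps that preserve the level. For $e\in\B$ and $u\in\B\ot X$, put
\[
e*u=\big(m(\id\ot\cS)\ot\id\big)(\id\ot c^2)(c\ot\id)(e\ot u),
\]
where $m$ is the multiplication.

\begin{lemma}\label{lem:PhiPsi}
\begin{enumerate}
\item The kernels of $\Phi_t$ and $\Psi_t$ are submodules and subcomodules, and $\ker\Psi_t\subseteq\ker\Phi_t$. Homogeneous $t$-singular vectors of positive level lie in $\ker\Psi_t$.
\item $\Phi_0=\id$, and $\Psi_t=\id$ if $t_2=0$.
\item $\Phi_t$ is the identity on $X$, and for $b\in\B$,
\begin{equation}\label{eq:Phi}
\Phi_t(bu)=t^{\deg b^{(2)}}\,b^{(1)}\big(b^{(2)}*\Phi_t(u)\big).
\end{equation}
In particular $\Phi_t$ is a morphism in $\ydh$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $b\mapsto b_{(1)}\cS_\cH\pi(b_{(2)})$ takes values in the coinvariants $\cH^{\operatorname{co}\pi}$, which are $\B$, respectively $K$. The multiplication $\cH^{\operatorname{co}\pi}\ot\pi\sM(X)\to\sM(X)$ is bijective. Write $\Phi_t(u)$, respectively $\Psi_t(u)$, as $\sum y_iu_i$ accordingly. As $\lambda_t\pi=(\pi\ot\pi)\lambda_t$, we get
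\begin{equation}\label{eq:cotensor}
(\id\ot\pi)\lambda_t(u)=\sum(y_i\ot1)\lambda_t(u_i).
\end{equation}
So our maps have the same kernels as the corresponding $(\id\ot\pi)\lambda_t$. Now (1) follows from \eqref{eq:coaction} and coassociativity.

In the cases of (2) we have $\sigma_t=\sigma_t\pi$. Then \eqref{eq:coaction} gives $(\id\ot\pi)\lambda_t(yu)=(y\ot1)\lambda_t(u)$ for $y\in\cH^{\operatorname{co}\pi}$ and $u\in\pi\sM(X)$, which proves (2).

For (3), write $\Phi_t(u)=y\ot x$ and $e=b^{(2)}$, omitting sums, and let negative subscripts refer to $H$-coactions. By \eqref{eq:coaction}, \eqref{eq:cotensor} and the formulas for the bosonization,
\[
(\id\ot\pi)\lambda_t(bu)=t^{\deg e}\,b^{(1)}e_{(-3)}\,y\,x_{(-1)}\cS_\cH(e_{(-1)})\,\cS(e_{(0)})\ot e_{(-2)}x_{(0)}.
\]
With $y'\ot x'=e_{(-1)}\cdot(y\ot x)$, this is $t^{\deg e}b^{(1)}y'x'_{(-1)}\cS(e_{(0)})\ot x'_{(0)}$. Moving $x'_{(-1)}$ to the right of $\cS(e_{(0)})$ gives \eqref{eq:Phi}.
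\end{proof}

\subsection{Shapovalov determinants}

\begin{lemma}\label{lem:binomial}
The determinant of $\Phi_t$ on $\sM(X)^\beta$ is a product of irreducible binomials $1-\zeta t^\mu$, with $\zeta\in\kk^\times$.
\end{lemma}

\begin{proof}
Let $\Omega_t(u)=\cS_\cH(u_{(-1)})u_{(0)}$. By \eqref{eq:coaction}, $\Omega_t(bu)=\cS_\cH^2\sigma_t(b)\,\Omega_t(u)$. Hence $\Omega_t=t^\delta\Omega_{(1,1)}$ in degree $\delta$. Let $\Omega'$ be defined in the same way from the $H$-coaction. It is bijective, with inverse $u\mapsto\cS_\cH^{-2}(u_{(-1)})u_{(0)}$.

Suppose that the determinant vanishes at $t$. As $\ker\Phi_t$ is a graded subcomodule, it contains a nonzero $t$-singular vector $u$ of some degree $\delta$ with $0\neq\delta\le\beta$. Then $\Omega_t(u)=\Omega'(u)$. So $t^\delta$ is a root of the polynomial $\det(\Omega'-y\,\Omega_{(1,1)})$, computed in degree $\delta$, whose constant term is nonzero. Thus the zero set lies in finitely many curves $t^\delta=y$ with $y\ne0$. Since $\Phi_0=\id$, the lemma follows.
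\end{proof}

Put $e_\mu(\beta)=\dim(P_\mu\ot N_\mu)^\beta$. By Lemma \ref{lem:fact}, $e_\mu(\beta)\le\dim\B^\beta$.

\begin{proposition}\label{pro:det}
There are polynomials $D^X_{r\mu}\in\kk[y]$, with constant term $1$ and degree at most $r\,d(r\mu)\dim X$, such that for all $\beta$,
\[
\det\big(\Phi_t|_{\sM(X)^\beta}\big)=\prod_\mu\prod_{r\ge1}D^X_{r\mu}(t^\mu)^{e_\mu(\beta-r\mu)}.
\]
\end{proposition}

\begin{proof}
We fix $\mu$, drop it from the notation, and compute the product of the binomials in $t^\mu$. Let $N'=\cS(N)$ and $J=\B_{>0}\B+\B\B_{<0}$. By Lemma \ref{lem:fact}, $\B=PQN=PNQ=NQP$. Applying $\cS$ to the last expression gives $\B=\cS(P)\cS(Q)N'$. The augmentation ideals satisfy $P^+\subset\B_{>0}$ and $N^+\subset\B_{<0}$, while $\omega$ vanishes on the degrees of $Q$. Comparing degrees, we get
\[
\B_{>0}\B=P^+\B,\qquad\B\B_{<0}=\B N^+=\B N'^+,\qquad\B=Q\oplus J=\cS(Q)+J.
\]
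Let $\pr:\B\to Q$ be the projection along $J$. It follows that $\pr\circ\cS$ is bijective on $Q$. Also $\B=PQN'$, by induction on the degree, so $P\ot Q\ot N'\to\B$ is bijective by a dimension count. Consequently the map
\[
G:P\ot N\ot\B\ot X\to\B\ot X,\qquad G(f\ot e\ot u)=f(e*u),
\]
restricts to an isomorphism $G_0$ on $P\ot N\ot Q\ot X$.

Take $s\in(\kk^\times)^2$ and a variable $z$, and define $t=sz^\omega$ by $t^\beta=s^\beta z^{\omega(\beta)}$. For $b\in Q^{r\mu}$, all second tensorands of $\Delta(b)$ have $\omega\ge0$. So \eqref{eq:Phi} gives
\[
\Phi_t(b\ot x)=\phi(s^\mu)(b\ot x)+O(z),
\]
where $\phi(y):Q^{r\mu}\ot X\to\B^{r\mu}\ot X$ is polynomial in $y$ of degree at most $r$, and $\phi(0)$ is the inclusion. For homogeneous $f\in P$ and $e\in N$, the dominant terms in \eqref{eq:Phi} come from $f\ot1$ and $1\ot e$. Hence
\begin{equation}\label{eq:leading}
\Phi_t(feb\ot x)=t^{\deg e}\Big(G\big(f\ot e\ot\phi(s^\mu)(b\ot x)\big)+O(z)\Big).
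\end{equation}

Let $\bar\phi=(\pr\ot\id)\phi$, and let $D^X_{r\mu}(y)$ be the determinant of $\bar\phi(y)$ on $Q^{r\mu}\ot X$. Filter $P\ot N\ot Q\ot X$ by the total degree of the first two factors. The map $\phi-\bar\phi$ has values in $J\ot X$, and $J=P^+QN'+PQN'^+$. Therefore $G_0^{-1}G(\id\ot\id\ot\phi)$ is block triangular, with diagonal part $\id\ot\id\ot\bar\phi$.

By \eqref{eq:leading}, the lowest coefficient in $z$ of our determinant is then
\[
\prod_{r\geq1}D^X_{r\mu}(s^\mu)^{e_\mu(\beta-r\mu)},
\]
up to a nonzero scalar and a monomial in $s$. By Lemma \ref{lem:binomial}, it is also the product of the binomials in $s^\mu$, up to factors of the same kind. Both expressions have constant term $1$, so they are equal.
\end{proof}

\begin{lemma}\label{lem:singular}
Let $\gamma\in\N_0^2$ be primitive with $Q^\gamma\ne0$. There is $\zeta\in\kk^\times$ with the following property: whenever $t\in(\kk^\times)^2$ and $t^\gamma=\zeta$, there is a nonzero morphism $Q^\gamma\to\sM(\kk)^\gamma$ in $\cC$ whose image consists of $t$-singular vectors.
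\end{lemma}

\begin{proof}
Take $\mu=\gamma$ and $X=\kk$ in the preceding proof. All the maps there are morphisms in $\ydh$, so we may apply $\Hom(Q^\gamma,-)$ to them. The determinant of $\Phi_t$ on $\Hom(Q^\gamma,\B^\gamma)$ can vanish only where $\Phi_t$ is not injective on $\B^\gamma$, so it is again a product of binomials. Its part in $y=t^\gamma$ is the determinant of $\bar\phi(y)=\id+y\pr\circ\cS$ on $\Hom(Q^\gamma,Q^\gamma)$. This is not constant, since $\pr\circ\cS$ is bijective. Let $\zeta$ be a root.

Parametrize the curve $t^\gamma=\zeta$ by $t=sz^\omega$, $z\in\kk^\times$. Choose a vector $f(z)$ with coprime coordinates in the kernel of $\Phi_t$ on $\Hom(Q^\gamma,\B^\gamma)[z^{\pm1}]$. It is nonzero at every $z\in\kk^\times$. By Proposition \ref{pro:det}, for all but finitely many $z$ the map $\Phi_t$ is injective in all degrees $\beta\le\gamma$ other than $\gamma$. For such $z$ the image of $f(z)$ is $t$-singular, by Lemma \ref{lem:PhiPsi}(1). This is a closed condition, so it holds for all $z$.
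\end{proof}

\subsection{Trivial double braidings}\label{subsec:crit}
Now $\kk$ is again arbitrary. For $n\in\N$, let $n'$ be the largest divisor of $n$ that is nonzero in $\kk$.

\begin{proposition}\label{pro:crit}
Assume that $A$ is finite-dimensional, with top degree $T$. Let $\gamma\in\N_0^2$ be primitive of level $n\ge1$, with $Q^\gamma$ simple. Let $\mathcal D$ be the set of all $\delta=r\mu$, with $r\geq1$ and $\mu\ne\alpha_1,\gamma$, such that $d(\delta)\ne0$ and
\[
\B^{\gamma-\alpha_1-\delta}\ne0\qquad\text{or}\qquad\B^{\gamma+(T+1)\alpha_1-\delta}\ne0.
\]
Then $V\perp Q^\gamma$, provided that
\begin{equation}\label{eq:crit}
(1+\dim V)\sum_{r\mu\in\mathcal D}r\,d(r\mu)\gcd(\lv(\mu),n)<n'.
\end{equation}
\end{proposition}

\begin{proof}
The smallest subobject $Y\subseteq Q^\gamma$ with $V\perp Q^\gamma/Y$ is generated by the second tensorands of $(\id-c^2)(V\ot Q^\gamma)$. Its formation commutes with field extensions, and it suffices to show that $Y\ne Q^\gamma$. So we may assume that $\kk$ is algebraically closed, drop the simplicity of $Q^\gamma$, and look for a nonzero quotient $U$ of $Q^\gamma$ with $V\perp U$. Throughout, $t=(1,t_2)$.

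\smallbreak
\emph{An exact sequence.} Let $\partial:\sM(X)\to V\ot\sM(X)$ be the component of $\lambda_t$ in $(V\#H)\ot\sM(X)$, followed by the counit of $H$. Since $t_1=1$, \eqref{eq:coaction} gives, for $v\in V$,
\begin{equation}\label{eq:partial}
\partial(vu)=(\id-c^2)(v\ot u)+(\id\ot m)(c\ot\id)(v\ot\partial u).
\end{equation}
An element $u\in A\ot X$ with $\partial u=0$ is $t$-singular. Indeed, the component of $\lambda_t(u)$ of degree $\alpha_1$ vanishes, and the higher ones then vanish by coassociativity, because $A$ is a Nichols algebra. In particular $V\subset\sM(\kk)$ consists of $t$-singular vectors.

Recall that $A^T$ is the one-dimensional space of integrals $\{a\in A:Va=0\}$. Take $X=(A^T)^*$, and let $u_0$ span the trivial object $A^T\ot X$. Write $\partial u_0=\sum v_i\ot u_i$, with $(v_i)$ a basis of $V$. By \eqref{eq:partial}, $\sum v_{(-1)}\cdot v_i\ot v_{(0)}u_i=0$ for all $v\in V$. Using the antipode of $H$, we get $Vu_i=0$. As $u_i\in A^{T-1}\ot X$, this forces $u_i=0$. Thus $u_0$ is $t$-singular, and we have linear and colinear maps
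\[
\sM(V)\xrightarrow{\ \iota\ }\sM(\kk)\xrightarrow{\ \eta\ }\sM(X),\qquad\iota(b\ot v)=bv,\quad\eta(b)=bu_0.
\]
They raise degrees by $\alpha_1$ and $T\alpha_1$, so they commute with $\Psi_t$. Since $\B\simeq K\ot A$, we have $\ker\eta=\B V=\operatorname{im}\iota$.

\smallbreak
\emph{Choice of $t$.} Let $\zeta$ be as in Lemma \ref{lem:singular}. There are $n'$ values of $t_2$ with $t^\gamma=t_2^n=\zeta$. We claim that for one of them $\Psi_t$ is invertible on both
\begin{equation}\label{eq:spaces}
\sM(V)^{\gamma-\alpha_1}\qquad\text{and}\qquad\sM(X)^{\gamma+(T+1)\alpha_1}.
\end{equation}
Regard the determinant of $\Psi$ on one of these spaces as a polynomial in both variables, and let $F$ be an irreducible factor. By Lemma \ref{lem:PhiPsi}(1) and the Nullstellensatz, $F$ divides the determinant of $\Phi$. So $F$ is a binomial factor of some $D^V_{r\mu}(t^\mu)$ or $D^X_{r\mu}(t^\mu)$ occurring with positive exponent in Proposition \ref{pro:det}.

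We have $\mu\ne\alpha_1$ by Lemma \ref{lem:PhiPsi}(2). We have $\mu\ne\gamma$ because $\B$ vanishes in the degrees $-\alpha_1$ and $(T+1)\alpha_1$, and in negative levels. Hence $r\mu\in\mathcal D$. Each such binomial vanishes at no more than $\gcd(\lv(\mu),n)$ of our values of $t_2$. The claim now follows from \eqref{eq:crit} and the degree bounds in Proposition \ref{pro:det}.

\smallbreak
\emph{Conclusion.} Fix such a $t$, and let $U\subset\sM(\kk)^\gamma$ be the image of the morphism in Lemma \ref{lem:singular}. Then $\Psi_t(U)=0$. On the other hand, $\Psi_t$ is bijective on $(\operatorname{im}\iota)^\gamma$, which is a quotient of the first space in \eqref{eq:spaces}. So $\eta$ is injective on $U$.

The subspace $V\eta(U)$ lies in $\ker\Psi_t$ and in the second space in \eqref{eq:spaces}, so it is zero. Also $\partial\eta(U)=0$, as $\eta(U)$ is $t$-singular. Now \eqref{eq:partial} shows that $c^2=\id$ on $V\ot\eta(U)$.
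\end{proof}

\section{Rank two case}\label{sec:rank2}

\begin{theorem}\label{thm:rank2}
Let $M$ be a pair of simple objects of $\cC$ with $\gdim\B(M)<\infty$. Then $\sR(M)$ is finite.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:rank2}}
We assume that $\sR(M)$ is infinite. The plan is to extract a periodic limit from the reflections of $M$, and to verify \eqref{eq:crit} for that limit.

\subsubsection{The reflected pairs}
By Lemma \ref{lem:growth}, there are pairs $M^{(j)}$, $j\in\Z$, such that $M^{(0)}=M$ and $M^{(j+1)}$ is $\rho_2M^{(j)}$ with its entries exchanged. Put $a_j=-c_{21}^{M^{(j-1)}}=-c_{12}^{M^{(j)}}$. Define $g_j\in\mathrm{SL}_2(\Z)$ by
\[
g_0=\id,\qquad g_j=g_{j-1}\mathsf g(a_j),\qquad\mathsf g(a)=\begin{pmatrix}0&1\\-1&a\end{pmatrix}.
\]
The columns of $g_j$ are $-\beta_j$ and $\beta_{j+1}$, where the $\beta_j$ are real roots and $\beta_{j-1}+\beta_{j+1}=a_j\beta_j$. By \eqref{eq:refl}, the function $d$ of $M^{(j)}$ is $d_j=d\circ g_j$. Moreover $M^{(j)}\simeq(Y_j^*,Y_{j+1})$, where $Y_j=Q^{\beta_j}(M)$. By \eqref{eq:string},
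\begin{equation}\label{eq:a}
a_j+1=\min\{i\geq0:d_j(i,1)=0\},\qquad a_{j+1}+1=\min\{i\geq0:d_j(1,i)=0\}.
\end{equation}

We have $\det(\beta_{j+1},\beta_j)=1$, and $d$ vanishes on the open cone spanned by $\beta_j$ and $\beta_{j+1}$. Finitely many of these cones, once closed, cannot cover a half-plane, since $\sR(M)$ is infinite. Therefore
\begin{equation}\label{eq:positive}
\det(\beta_j,\beta_i)>0\qquad\text{for all }i<j.
\end{equation}
In particular the $\beta_j$ span distinct lines, and $a_j=\det(\beta_{j+1},\beta_{j-1})\ge1$.

\subsubsection{Averages}
Let $\|\cdot\|$ be the operator norm for $|\cdot|$, so $\|\mathsf g(a)\|=1+a$. Put $n_S=2\max_{0\le j\le S}\|g_j\|$. We claim that, as $S\to\infty$,
\begin{equation}\label{eq:averages}
\sum_{j=1}^S(1+a_j)=O(S),\qquad\log n_S\asymp S,\qquad\sum_{j=1}^S\log(1+\dim Y_j)=O(S).
\end{equation}
Consider the Farey graph, whose vertices are the primitive vectors up to sign and whose edges are the bases of $\Z^2$. It is planar. For $1\le j\le S$ and $0\le i\le a_j$ it contains the edge $\{\beta_j,\beta_{j+1}-i\beta_j\}$, and each edge arises in this way at most twice. So these edges have at least $\frac16\sum_{j=1}^S(1+a_j)$ endpoints. The endpoints have norm at most $n_S$, and $d$ is nonzero on them by \eqref{eq:a}. Thus \eqref{eq:growth} gives a constant $C$ with
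\[
\sum_{j=1}^S(1+a_j)\le C\log n_S\le C\Big(1+\sum_{j=1}^S\log(1+a_j)\Big).
\]
The first two estimates follow, and the third is another application of \eqref{eq:growth}.

Define $\E=\{j_0<j_1<\cdots\}$ by letting $j_0=0$, and letting $j_{k+1}$ be the first index $j>j_k$ with $\|g_j\|\ge2\|g_{j_k}\|$. Then
\begin{equation}\label{eq:record}
\|g_i\|\le\|g_j\|\qquad\text{for }0\le i\le j,\ j\in\E,
\end{equation}
and $\|g_{j_{k+1}}\|\le2(1+a_{j_{k+1}})\|g_{j_k}\|$. If $h=|\E\cap[1,S]|$, then $\log y\le\sqrt y$ and the Cauchy--Schwarz inequality give
\[
\log n_S\le\log4+\sum_{k=1}^h\log(2+2a_{j_k})\le\log4+O(\sqrt{hS}).
\]
By \eqref{eq:averages}, $\E$ has positive lower density.

\subsubsection{A periodic limit}\label{step:limit}
Consider the points
\[
\pt_j=\big(d_j,(a_{j+i})_{i\in\Z}\big)\in\N_0^{\Z^2}\times\N^\Z.
\]
The product topology makes this a Polish space. We have $\pt_{j+1}=\tau\pt_j$ for the homeomorphism $\tau(f,(b_i)_i)=(f\circ\mathsf g(b_1),(b_{i+1})_i)$. Let $\mathcal X$ be the closure of $\{\pt_j:j\in\Z\}$.

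We claim that $\mathcal X$ is countable. By \eqref{eq:a}, which is a closed condition, a point of $\mathcal X$ is determined by its first coordinate. So it suffices to count the limits of the Hilbert series of the $\B(M^{(j)})$. Along a convergent sequence, the dimensions of the two entries of $M^{(j)}$ are eventually constant. Choose bases. The coefficients of the Hilbert series are the ranks of the quantum symmetrizers, whose entries lie in the polynomial ring $\Lambda$ over $\Z$ in the coefficients of the braiding. These ranks depend only on the ideal $I_j\subset\Lambda$ of polynomials that vanish at the braiding of $M^{(j)}$. Passing to a subsequence, we may assume that each element of $\Lambda$ lies in almost all of the $I_j$ or in almost none. The elements of the first kind form an ideal, which determines the limit series through the minors it contains. As $\Lambda$ is countable and Noetherian, it has countably many ideals. The claim follows.

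Now consider the measures on $\mathcal X$
\[
\nu_S=\frac1S\sum_{1\le j\le S}\operatorname{Dirac}(\pt_j),\qquad\nu_S'=\frac1S\sum_{1\le j\le S,\ j\in\E}\operatorname{Dirac}(\pt_j).
\]
By \eqref{eq:averages} and the bound $d_j(\delta)\le(\dim Y_j+\dim Y_{j+1})^{|\delta|}$, the distributions of each coordinate form a tight family. Hence the measures are tight. By Prokhorov's theorem they converge weakly to measures $\nu$ and $\nu'$ along some sequence of values of $S$, to which we restrict from now on. The probability measure $\nu$ is $\tau$-invariant, and $0\ne\nu'\le\nu$.

As $\mathcal X$ is countable, $\nu'$ has an atom $\pt_*=(d_*,(a_i^*))$, of mass $\epsilon>0$ say. All points of its orbit have the same positive $\nu$-mass, so $\pt_*$ is periodic. Let $q$ be its least period. Define $g_j^*$ and $\beta_j^*$ from the $a_i^*$ as before, and put $w=g_q^*$. Then $d_*\circ w=d_*$ and $w\beta_j^*=\beta_{j+q}^*$, and the $\beta_j^*$ satisfy \eqref{eq:positive}.

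For $L\ge1$, choose an open neighbourhood $O_L$ of $\pt_*$ such that $\pt_j\in O_L$ implies:
\begin{itemize}
\item $a_{j+i}=a_i^*$ for $|i|\le L$, and $d_j(\delta)=d_*(\delta)$ for $|\delta|\le L$;
\item $\pt_{j+i}\notin O_L$ if $0<i\le L$ and $q\nmid i$.
\end{itemize}
Let $\E_L=\{j\in\E:j\ge L,\ \pt_j\in O_L\}$. For every $L$,
\begin{equation}\label{eq:density}
\liminf_S|\E_L\cap[1,S]|/S\ge\epsilon.
\end{equation}

\subsubsection{The matrix $w$ is hyperbolic}
Otherwise $\|w^i\|=O(i)$. For $j\in\E_L$ and $0\le i\le L$ we would have $\|g_{j+i}\|=O(L)\|g_j\|$, so $[j,j+L]$ would contain $O(\log L)$ elements of $\E$. The upper density of $\E_L$ would be $O(L^{-1}\log L)$, contradicting \eqref{eq:density} for large $L$.

Thus $w$ has real eigenvalues $\xi^{\pm1}$ with $|\xi|>1$, and no nontrivial power of $w$ has a rational eigenvector.

\subsubsection{The support of $d_*$ consists of finitely many $\langle w\rangle$-orbits}\label{step:orbits}
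Let $\mu_1,\dots,\mu_h\in\Z^2$ be primitive vectors whose lines lie in distinct $\langle w\rangle$-orbits, and let $R\in\N$. It suffices to bound
\[
\kappa=\sum_{s=1}^h\log\sum_{r=0}^Rd_*(r\mu_s)
\]
independently of these choices.

Let $v$ be an eigenvector of $w$ for $\xi^{-1}$. For $j\in\E_L$ and $i=\lfloor L/q\rfloor$ we have $g_j=g_{j-iq}w^i$. So $|g_jv|\le|\xi|^{-i}\|g_j\|\,|v|$ by \eqref{eq:record}. Each pair $\mu_s,v$ is a basis of $\mathbb R^2$. Hence there is $\epsilon'>0$ such that, for all large $L$,
\[
|g_j\mu_s|\ge\epsilon'\|g_j\|,\qquad j\in\E_L,\ 1\le s\le h.
\]

Suppose that $g_j\mu_s=\pm g_{j'}\mu_{s'}$, with $j=j_k<j'=j_{k'}$ in $\E_L$. Then $\epsilon'2^{k'-k}\le|\mu_s|$, so $k'-k\le b$ for some $b\in\N$ independent of $L$. Moreover $j'-j>L$. Indeed, otherwise $g_j^{-1}g_{j'}$ would be a positive power of $w$ carrying the line of $\mu_{s'}$ to that of $\mu_s$, which is impossible. Thus $j_{k+b}-j_k>L$. At most $b+bS/L$ indices $j_k\le S$ have this last property, and we discard them.

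Fix $L$ large. By \eqref{eq:density}, for large $S$ we retain at least $\epsilon S/2$ indices $j\in\E_L\cap[1,S]$. The corresponding vectors $g_j\mu_s$ span pairwise distinct lines, and $d(rg_j\mu_s)=d_*(r\mu_s)$ for $0\le r\le R$. Now \eqref{eq:growth} gives
\[
\tfrac12\epsilon S\kappa\le C\log\big(n_SR\max_s|\mu_s|\big).
\]
Letting $S\to\infty$ and using \eqref{eq:averages}, we obtain the required bound.

\subsubsection{Verifying the criterion}
Choose real linear forms $\omega_\pm$ with
\[
\omega_\pm\circ w=\xi^{\pm1}\omega_\pm,\qquad\det(x,y)=\omega_+(x)\omega_-(y)-\omega_-(x)\omega_+(y).
\]
They do not vanish on $\Z^2\setminus\{0\}$. By \eqref{eq:positive}, $\det(w^r\beta_j^*,\beta_i^*)>0$ for all large $r$. Hence $\xi>1$ and, after changing both signs if needed, $\omega_\pm(\beta_j^*)>0$ for all $j$.

Fix $k\in\{0,1\}$, and put $\alpha=-\beta_k^*$ and $\gamma=w^L\beta_2^*$. We examine \eqref{eq:crit} as $L\to\infty$, for the function $d_*$ in the basis $\alpha,\beta_{k+1}^*$. The inequality makes sense, because all its ingredients can be read from this function. In particular $T+1$ is the least $r>0$ with $d_*(r\alpha)=0$, which exists by \S\ref{step:orbits}.

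Let $\Gamma$ be the set of nonzero vectors of $\N_0\alpha+\N_0\beta_{k+1}^*$ at which $d_*\ne0$. Its elements satisfy $\det(\,\cdot\,,\beta_k^*)\ge0$. For a fixed $\delta_0\in\Z^2$,
\[
\det(w^i\delta_0,\beta_k^*)=\xi^i\omega_+(\delta_0)\omega_-(\beta_k^*)-\xi^{-i}\omega_-(\delta_0)\omega_+(\beta_k^*).
\]
So the set of $i$ with $w^i\delta_0\in\Gamma$ is bounded below if $\omega_-(\delta_0)>0$, and bounded above if $\omega_+(\delta_0)<0$. By \S\ref{step:orbits}, the positive values of $\omega_-$ on $\Gamma$ have finite sum, and so do the negative values of $\omega_+$. Every degree in the support of the Hilbert series is a sum of distinct elements of $\Gamma$. Hence $\omega_-$ is bounded above and $\omega_+$ is bounded below on that support.

Let $\delta\in\mathcal D$. Then $\delta$ and one of $\gamma-\alpha-\delta$, $\gamma+(T+1)\alpha-\delta$ lie in the support. It follows that $|\omega_-(\delta)|=O(1)$ and $|\omega_+(\delta)|=O(\xi^L)$. Thus $\delta=w^i\delta_0$, with $\delta_0$ in a fixed finite set and $-O(1)\le i\le L+O(1)$.

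Write $\delta=r\mu$. Both $r$ and $d_*(\delta)$ are bounded. The integer $\gcd(\lv(\mu),n)$ divides $\det(\alpha,\delta)$ and $\det(\gamma,\delta)$. These are nonzero, and of size $O(\xi^i)$ and $O(\xi^{L-i})$ respectively. So the left side of \eqref{eq:crit} is
\[
O\Big(\sum_i\min(\xi^i,\xi^{L-i})\Big)=O(\xi^{L/2}).
\]

On the other hand, $n=\det(\gamma,\beta_k^*)\asymp\xi^L$. In characteristic zero $n'=n$. In characteristic $p$, we restrict to those $L$ with $w^L\equiv\id$ modulo $pa_1^*$. Then $n$ is congruent modulo $pa_1^*$ to $\det(\beta_2^*,\beta_k^*)\in\{a_1^*,1\}$, so $n'\ge n/a_1^*$. In either case there is an $L\geq1$ for which \eqref{eq:crit} holds for both $k=0$ and $k=1$.

\subsubsection{End of the proof}
The value of $T$ and both sides of \eqref{eq:crit} depend on finitely many values of $d$. Take $j$ with $\pt_j$ close enough to $\pt_*$, and put $l=j+2+Lq$. Proposition \ref{pro:crit} applies to $M^{(j)}$ and to $M^{(j+1)}$, with the vectors $g_j^{-1}\beta_l$ and $g_{j+1}^{-1}\beta_l$ respectively. We get $Y_j^*\perp Y_l$ and $Y_{j+1}^*\perp Y_l$.

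By \eqref{eq:positive}, $g_j^{-1}\beta_{l-1}\in\N_0^2$. So $Y_{l-1}$ is a subquotient of a tensor power of $Y_j^*\oplus Y_{j+1}$, and therefore $Y_{l-1}^*\perp Y_l$. This means that $a_l=0$, a contradiction.\qed

\section{Arbitrary rank}\label{sec:all}

\begin{theorem}\label{thm:all}
Let $M$ be a tuple of simple objects of $\cC$ with $\gdim\B(M)<\infty$. Then $\sR(M)$ is finite.
\end{theorem}

\begin{proof}
We use induction on $\theta$. The case $\theta=1$ is trivial and $\theta=2$ is Theorem \ref{thm:rank2}. Let $\theta\ge3$ and $\J=\{3,\dots,\theta\}$, and let $\beta\mapsto\bar\beta$ be the projection onto the first two coordinates.

By \S\ref{subsec:nichols} and Lemma \ref{lem:growth}, $K=K_\J(M)$ is the Nichols algebra of a pair $(Z_1,Z_2)$ of finite-dimensional simple Yetter--Drinfeld modules over $\B(M_\J)\#H$. This Hopf algebra has bijective antipode, and $\gdim K<\infty$. By Theorem \ref{thm:rank2}, $\sR(Z_1,Z_2)$ is a finite set $\{\gamma_1,\dots,\gamma_r\}$. We number it so that $\det(\gamma_a,\gamma_b)<0$ for $a<b$.

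The Hilbert series of $K$ is the product of those of the $Q_\mu$ with $\bar\mu\ne0$, and all coefficients are nonnegative. Set $\mathbf x_j=1$ for $j\in\J$. Uniqueness of the factorization along rays shows that, for each $\mu\in\sR(M)$, the vector $\bar\mu$ lies in some $\N_0\gamma_b$. In other words, $\sR(M)$ is covered by the kernels of the forms $\varphi_b(\beta)=\det(\bar\beta,\gamma_b)$.

We show by induction on $b$ that $\sR(M)\cap\ker\varphi_b$ is finite. An element of $\sR(M)$ at which $\varphi_b$ is negative lies in $\ker\varphi_a$ for some $a<b$, so there are finitely many of them. Let $M'$ and $w$ be given by Lemma \ref{lem:tits} for $\varphi_b$. The set $\J'=\{i:\varphi_b(w\alpha_i)=0\}$ is a proper subset of $\I$. By \eqref{eq:refl}, $w^{-1}$ maps $\sR(M)\cap\ker\varphi_b$ into $\pm\sR(M'_{\J'})$. This set is finite by Lemma \ref{lem:growth} and the induction on $\theta$.
\end{proof}

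\begin{proof}[Proof of Theorem \ref{thm:main}]
If (1) holds, then $M$ admits all reflections and has finitely many real roots, by Lemma \ref{lem:growth} and Theorem \ref{thm:all}. Thus we may assume these two properties. Lemma \ref{lem:tits} for $\varphi=-\hgt$ shows that $\sR(M)$ is the set of positive real roots. By Lemma \ref{lem:fact}, the Hilbert series of $\B(M)$ is the finite product
\begin{equation}\label{eq:hilbert}
\prod_{\beta\in\sR(M)}\ \sum_{r\ge0}\dim\B^r(M_\beta)\,\mathbf x^{r\beta},
\end{equation}
as is also known from \cite[Chapter 14]{HS2}. It has polynomial growth if and only if each factor does.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:diag}
Let $V$ be a finite-dimensional braided vector space of diagonal type over any field. Then $\gdim\B(V)<\infty$ if and only if its root system is finite.
\end{corollary}

\begin{proof}
Realize $V$ as a sum of one-dimensional Yetter--Drinfeld modules over $\kk\Z^\theta$. The root system defined by a PBW basis is finite exactly when $V$ admits all reflections and has finitely many real roots \cite[\S6]{HS1}. Each $M_\beta$ is one-dimensional, so $\gdim\B(M_\beta)\le1$, and Theorem \ref{thm:main} applies.
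\end{proof}

The finite root systems in question are listed in \cite{H} in characteristic zero. For positive characteristic, see \cite{HW,LYQW} and the references there.

\medbreak
A Yetter--Drinfeld module is \emph{braid-indecomposable} if it has no decomposition $U'\oplus U''$ with $U',U''\ne0$ and $U'\perp U''$.

\begin{corollary}\label{cor:groups}
Let $M$ be a tuple of $\theta\ge2$ finite-dimensional absolutely simple Yetter--Drinfeld modules over a non-abelian group $G$. Assume that $\bigoplus_iM_i$ is braid-indecomposable and that its support generates $G$. If $\gdim\B(M)<\infty$, then $\dim\B(M)<\infty$, and $M$ appears in the classification of \cite{HV1,HV2}.
\end{corollary}

\begin{proof}
Under these hypotheses, $\B(M)$ is finite-dimensional if and only if $M$ admits all reflections and its Weyl groupoid is finite. This is \cite[Theorem 2.1]{HV1} for $\theta=2$, and \cite[Theorem 2.5]{HV2} for $\theta\ge3$. Now apply Theorem \ref{thm:main}.
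\end{proof}

Following \cite{ACG}, a finite rack is \emph{of type C} if it has a subrack $Y=R\sqcup S$ such that $R$ and $S$ are orbits of the inner group of $Y$, some $r\in R$ and $s\in S$ satisfy $r\triangleright s\ne s$, and
\begin{equation}\label{eq:typeC}
\min\{|R|,|S|\}>2\qquad\text{or}\qquad\max\{|R|,|S|\}>4.
\end{equation}

\begin{corollary}\label{cor:typeC}
Let $U$ be a finite-dimensional Yetter--Drinfeld module over a group. If its support is a rack of type C, then $\gdim\B(U)=\infty$.
\end{corollary}

\begin{proof}
We follow the argument of \cite[Theorem 2.9]{ACG} for the dimension. We may assume that $\kk$ is algebraically closed. Let $G$ be the subgroup generated by $Y$. The parts of $U$ supported on $R$ and on $S$ are Yetter--Drinfeld modules over $G$; choose simple submodules $M_1$ and $M_2$ of them. Their supports are $R$ and $S$. Since $r\triangleright s\ne s$, the group $G$ is not abelian and $M_1\not\perp M_2$.

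If $\gdim\B(U)<\infty$, then $(M_1,M_2)$ is one of the pairs in \cite[Theorem 2.1]{HV1}, by Corollary \ref{cor:groups}. Up to order, those pairs have dimensions $(1,3)$, $(1,4)$, $(2,2)$, $(2,3)$ or $(2,4)$. This contradicts \eqref{eq:typeC}.
\end{proof}

A finite subrack of a group, together with a $2$-cocycle, defines a Yetter--Drinfeld module over its enveloping group whose support is that rack. So Corollary \ref{cor:typeC} proves the conjecture in \cite[\S1.5]{A}.

\end{document}
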